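\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CL}{\mathcal{L}}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}

\begin{document}
\title{Floer theory and fixed points of icosahedral group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every symplectic action of the icosahedral group $A_5$ on the closed unit ball of $\R^{2n}$ has a fixed point. This fails for smooth actions on balls, and for symplectic actions on $\R^{2n}$. We deduce it from a theorem on $\CP^n$: a symplectic action of $A_5$ determines a projective representation $V$ of dimension $n+1$, and the fixed sets of all subgroups have the same components, dimensions and degrees as for the linear action on $P(V)$. As an application, we show that equivariant exact fillings of linear spheres are equivariantly contractible, for all finite groups whose composition factors are cyclic or $A_5$. The proofs use the product between twisted sectors in Floer theory.
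\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
A finite group of symplectomorphisms enters Floer theory in two ways. It acts on the Floer complexes of invariant Lagrangian submanifolds. In addition, each element $g$ has its own Floer complex, that of the diagonal and the graph of $g$, called a \emph{twisted sector}. Cho and Hong \cite{CH} developed the first aspect and defined equivariant Fukaya categories. They noted that a full orbifold theory also requires the twisted sectors, and proposed to reach Chen--Ruan cohomology through equivariant Lagrangians in $M\times M$. Hamiltonian Floer theory with twisted sectors has since been constructed for global quotients in \cite{MSS}. In this paper we use the product between different sectors to find points fixed by a whole non-solvable group.

Smith theory and its Floer-theoretic versions (\cite{SS}, \cite{AS}, \cite{BLM}) work one prime at a time, and topology gives no fixed point theorem for $A_5$. Floyd and Richardson \cite{FR} found an action of $A_5$ on a ball without fixed points. Such an action can be smooth \cite{Ol}, and even linear on the boundary \cite{LM}. The cotangent lift of the action on the interior is a symplectic action on $\R^{2n}$ without fixed points. Our first result is that the round ball behaves differently.

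\begin{theorem}[see Theorem \ref{thm:ball}]\label{thm:A}
Let $A_5$ act by symplectomorphisms on the closed unit ball of $\R^{2n}$, $n\geq 2$. Then the fixed set is non-empty and connected.
\end{theorem}

The action need not be linear on the boundary. The theorem follows from a description of all fixed sets for actions on projective space, which are not assumed to be Hamiltonian. Let $\Gamma\subset SU(2)$ be the binary icosahedral group. A symplectic action of $A_5$ on $\CP^n$ lifts canonically to an action of $\Gamma$ on the tautological line bundle $\CL$.

\begin{theorem}[see Theorem \ref{thm:cpn}]\label{thm:B}
For every symplectic action of $A_5$ on $\CP^n$, there is a complex representation $V$ of $\Gamma$ of dimension $n+1$ with the following property. Let $K\subset\Gamma$ be a subgroup, and let $\lambda:K\to U(1)$ be a character which occurs $m$ times in $V|_K$. Consider the set of $K$-fixed points at which $K$ acts on $\CL$ by $\lambda$. This set is empty if $m=0$. Otherwise it is a connected symplectic submanifold of complex dimension $m-1$ and of degree one.
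\end{theorem}

We also obtain an equivariant form of the Eliashberg--Floer--McDuff theorem, which says that an exact filling of the standard contact sphere is a ball.

\begin{theorem}[see Theorem \ref{thm:fill}]\label{thm:C}
Let $H$ be a finite group whose composition factors are cyclic or $A_5$, and let $U$ be a unitary representation of $H$ with $\dim U\geq2$. Then every $H$-equivariant exact filling of the unit sphere $S(U)$ is equivariantly contractible.
\end{theorem}

\subsection{Twisted sectors and the icosahedral inequality}
The Floer cohomologies of the elements of $\Gamma$ form an algebra. For $\CP^n$, duality forces every non-zero homogeneous element of this algebra to be invertible over any field. Products therefore never vanish, and we can compare the degree of a product with its Novikov exponent.

Here is the main computation, in the case where $A_5$ itself acts on $\CL$. Take generators $g_2,g_3,g_5$ of orders $2,3,5$ with product $1$. Let $m_p$ be the complex dimension of the set where $g_p$ fixes the fiber of $\CL$, with $m_p=-1$ if it is empty. In the sector of $g_p$, the first class of positive exponent has degree $n+m_p+2$ and exponent at least $1/p$. The product of these three classes has an integer exponent, and
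$$\tfrac12+\tfrac13+\tfrac15>1.$$
So its exponent is at least $2$, and its degree is at least $4(n+1)$. This says that
$$d=\tfrac12(m_2+m_3+m_5-n)\geq-1.$$
When $d\geq0$, another non-zero product has area zero. It counts constant maps to the common fixed set, which must then be non-empty and of dimension $d$. For a ball, we apply the inequality to the quotient $\CP^{n-1}$ of its boundary. Passing to the compactification $\CP^n$ of the ball raises $d$ by one, so a fixed point exists.

\subsection{Earlier work}
Atallah and Shelukhin \cite{AS} determined the Floer theory of a single Hamiltonian diffeomorphism of prime order on a monotone manifold, and Proposition \ref{prop:sector} is close to their results. Mundet i Riera \cite{Mu} proved the Jordan property for Hamiltonian groups. In dimension four, finite groups acting locally linearly and homologically trivially on $\CP^2$ are subgroups of $PU(3)$ by \cite{HL}, \cite{Wi}. In high dimensions, smooth actions on $\CP^n$ can have exotic fixed sets \cite{KP}.

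Several of our tools have precedents. Ages and the group-graded product come from \cite{CR}, \cite{FG}. Lemma \ref{lem:div} is familiar from crossed Frobenius algebras \cite{Tu}. Entov \cite{En} used Floer products to obtain eigenvalue inequalities, and Lemma \ref{lem:degree} resembles the action-index relations of \cite{GG}. For linear actions, the inequality $d\geq-1$ follows from Scott's theorem \cite{Sc}.

\subsection{Limits of the results}
Our method treats no non-abelian simple group other than $A_5$; see Section \ref{sec:ex}. We do not prove that the actions are conjugate to linear ones, and we do not address the mirror symmetry conjectures of \cite{CH}.

\subsection*{Notations and Conventions}
We write $G=A_5=\Gamma/\langle z\rangle$, where $z=-1\in SU(2)$. The non-trivial elements of $G$ have order $2$, $3$ or $5$. The group $\Gamma$ is perfect, $H^2(\Gamma;U(1))=0$, and every element of $\Gamma$ is conjugate to its inverse. Actions are smooth but need not be effective. Dimensions of symplectic manifolds and of representations are complex dimensions. We write $\langle\ ,\ \rangle_K$ for the inner product of characters of $K$.

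\section{The character of an action}
\subsection{Quantum projective spaces}
We need to work in a class of manifolds which includes compactified fillings.

\begin{definition}
A \emph{quantum projective space} is a closed simply connected symplectic manifold $(M,\omega)$ of dimension $n\geq1$ such that, with $h=[\omega]$,
$$H^*(M;\Z)=\Z[h]/(h^{n+1}),\qquad c_1(M)=(n+1)h,$$
and $h^{*(n+1)}=T$ in quantum cohomology over $\Z[T^{\pm1}]$, where $\deg T=2n+2$.
\end{definition}

Thus $QH^*(M)=\Z[h^{\pm1}]$. The basic example is $\CP^n$ with lines of area one. Until the end of Section \ref{sec:fix}, $M$ is a quantum projective space with a symplectic action of $G$. We fix an invariant compatible almost complex structure $J_0$. Since $G$ acts trivially on cohomology, the Lefschetz formula gives
\begin{equation}\label{eq:lef}
\chi(M^g)=n+1\qquad\text{for all }g.
\end{equation}

Let $\CL\to M$ be a Hermitian line bundle with a connection of Chern form $-\omega$. A symplectomorphism lifts to an automorphism of $\CL$ preserving the connection, uniquely up to $U(1)$. By the properties of $\Gamma$ listed above, its action on $M$ has a unique lift to such an action on $\CL$. The element $z$ acts on $\CL$ by a sign $\sigma$. Like the spin profile of \cite{CH}, this sign is the obstruction to lifting the action of $G$ itself.

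For $K\subset\Gamma$ and a character $\lambda:K\to U(1)$, let $M(K,\lambda)$ be the set of points of $M^K$ at which $K$ acts on $\CL$ by $\lambda$. On a component $F$ of $M^g$, the group $\langle g\rangle$ acts on $\CL$ by a character $\lambda_F$, the \emph{weight} of $F$.

\begin{definition}
The \emph{character of the action} is the function
$$V(g)=\sum_{F\subset M^g}\chi(F)\,\lambda_F(g),\qquad g\in\Gamma.$$
\end{definition}

\begin{lemma}\label{lem:V}
$V$ is a virtual character of dimension $n+1$, and $V(zg)=\sigma V(g)$. Its restriction to $\langle g\rangle$ is $\sum_{F\subset M^g}\chi(F)\lambda_F$.
\end{lemma}
\begin{proof}
Choose an invariant triangulation in which the stabilizer $\Gamma_\Delta$ of each simplex $\Delta$ fixes it pointwise. Then $V=\sum(-1)^{\dim_\R\Delta}\Ind_{\Gamma_\Delta}^\Gamma\CL_\Delta$, summed over the orbits of simplices. The second claim is clear. For the last one, a power of $g$ either has the same fixed set as $g$ or lies in $\langle z\rangle$, and in the latter case we use \eqref{eq:lef}.
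\end{proof}

\subsection{Spherical triples}
Let $E$ be a representation of a finite group, $g$ an element, and $r\in\Q$. Write the eigenvalues of $g$ as $e^{2\pi i\theta_j}$ with $\theta_j\in[r,r+1)$, and put $\age_r(g,E)=\sum_j\theta_j$. This extends linearly to virtual representations. We abbreviate $\age=\age_0$.

\begin{definition}
A triple $(g_1,g_2,g_3)$ in $G$ with $g_1g_2g_3=1$ is \emph{spherical} if the orders $p_i$ of its members satisfy $\sum1/p_i>1$.
\end{definition}

Every subgroup of $G$ is generated by a spherical triple. For a cyclic subgroup, take $(1,g,g^{-1})$. For the others, take triples with orders $(2,2,2)$, $(2,2,3)$, $(2,2,5)$, $(2,3,3)$ and $(2,3,5)$.

Let a spherical triple generate $H\subset G$, and let $\Sigma\to\CP^1$ be the $H$-cover branched over three points with monodromies $g_i$. By the Riemann--Hurwitz formula, $\Sigma$ has genus zero.

\begin{lemma}\label{lem:RR}
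For every virtual representation $E$ of $H$,
\begin{align}
\textstyle\sum_i\age(g_i,E)&=\dim E-\dim E^H,\label{eq:RR}\\
\textstyle\sum_i\dim E^{g_i}&=\dim E+2\dim E^H.\label{eq:scott}
\end{align}
\end{lemma}
\begin{proof}
By linearity we may assume that $E$ is a representation. Local equivariant holomorphic maps from $\Sigma$ to $E$ are the sections of a bundle on $\CP^1$ of rank $\dim E$ and degree $-\sum\age(g_i,E)$. It has $H^0=E^H$ and $H^1=(H^1(\Sigma,\mathcal O)\otimes E)^H=0$. So \eqref{eq:RR} is the Riemann--Roch formula. Adding the formulas for $E$ and $E^*$ gives \eqref{eq:scott}.
\end{proof}

\section{Twisted sectors in Floer theory}
\subsection{Floer complexes and their products}
For $g\in\Gamma$, choose a $g$-invariant function $f_g$ on $M$ whose restriction to $M^g$ is Morse--Smale for the metric $\omega(\cdot,J_0\cdot)$. Let $X_g$ be the Hamiltonian vector field with $J_0X_g=\nabla f_g$. For small $\epsilon>0$, consider Floer's equation
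\begin{equation}\label{eq:floer}
\partial_su+J_t(\partial_tu-\epsilon X_g)=0,\qquad u(s,t+1)=g\cdot u(s,t),
\end{equation}
where $J_t$ is close to $J_0$ and $J_{t+1}=g_*J_t$. The asymptotic orbits are closed orbits of $\epsilon X_g$ of period at most $5$, so they are constant. Hence they are the critical points $x$ of $f_g|_{M^g}$, and they are non-degenerate. Let $\mu(x)$ be the Morse index in $M^g$.

For $g_1\cdots g_k=1$ in $\Gamma$, we also consider the flat $M$-bundle over a sphere with $k$ punctures and monodromies $g_i$. Its sections are equivariant maps from the associated cover to $M$. We impose a Cauchy--Riemann equation which agrees with \eqref{eq:floer} near each puncture, the puncture being placed at $s=-\infty$. The Hamiltonian term is supported on the ends and has size $O(\epsilon)$. An output for $g$ is treated as an input for $g^{-1}$. The \emph{area} $a(u)$ is the integral of $u^*\omega$ over a fundamental domain.

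Suppose that $u$ has limits $x_i$, and that $g_i$ acts on $\CL_{x_i}$ by $e^{2\pi i\tau_i}$. Then
\begin{gather}
a(u)+\textstyle\sum_i\tau_i\in\Z,\label{eq:area}\\
\operatorname{index}(u)=2n+2(n+1)a(u)-\textstyle\sum_i\big(\mu(x_i)+2\age(g_i,T_{x_i}M)\big).\label{eq:index}
\end{gather}
Indeed, $u^*\CL$ is an orbifold line bundle of degree $-a(u)$ with local weights $\tau_i$, which gives \eqref{eq:area}. Formula \eqref{eq:index} is the orbifold Riemann--Roch formula, since $u^*TM$ has degree $(n+1)a(u)$.

\begin{definition}
The complex $CF(g)$ is freely generated by the symbols $T^\tau x$, where $x$ is a critical point of $f_g|_{M^g}$, $\tau\in\Q$, and $g$ acts on $\CL_x$ by $e^{2\pi i\tau}$. We call $\tau$ the \emph{exponent}, and we set
$$\deg(T^\tau x)=\mu(x)+2\age(g,T_xM)+2(n+1)\tau.$$
\end{definition}

Solutions are counted with the weight $T^{a(u)}$. By \eqref{eq:area} and \eqref{eq:index}, the resulting operations are well defined and homogeneous. Signs are given by coherent orientations \cite{FH}, normalized to agree with the complex orientation on complex linear operators. Let $\CA_g(\Bbbk)$ be the cohomology of $CF(g)$ with coefficients in a ring $\Bbbk$. Since $M$ is monotone and simply connected, the following standard results apply for generic domain-dependent almost complex structures; see \cite{DS}, \cite{Se}, \cite{PSS}, \cite[Chapter 12]{MS} and \cite[Section 2]{To}.

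\begin{theorem}\label{thm:std}
\begin{enumerate}
\item The differential changes the parity of $\mu$. The pair-of-pants products $\CA_g\otimes\CA_{g'}\to\CA_{gg'}$ make $\bigoplus_{g\in\Gamma}\CA_g$ a graded associative unital algebra.
\item $\CA_1$ is isomorphic to $QH^*(M)$ as a graded $\Bbbk[T^{\pm1}]$-algebra.
\item Let $\int:\CA_1\to\Bbbk[T^{\pm1}]$ be the coefficient of $h^n$. For $g_1g_2g_3=1$ and $y_i\in\CA_{g_i}$, the value $\int y_1y_2y_3$ is the count of solutions with three inputs.
\item If $\Bbbk$ is a field, the pairing $\int yy'$ between $\CA_g$ and $\CA_{g^{-1}}$ is non-degenerate.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:pos}
For small $\epsilon$, every solution on a cylinder or a pair of pants has $a(u)\geq0$.
\end{lemma}
\begin{proof}
The energy of $u$ is non-negative and equals $a(u)+O(\epsilon)$, uniformly in $u$. By \eqref{eq:area}, $a(u)\in\frac1{60}\Z$.
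\end{proof}

\subsection{Solutions of area zero}
For spherical triples, the solutions of area zero can be found exactly. The argument is a variant of the one for small Hamiltonians in \cite{SZ}.

\begin{prop}\label{prop:zero}
Let $\epsilon$ be small, and let the almost complex structures be sufficiently close to $J_0$.
\begin{enumerate}
\item The area zero part of the differential on $CF(g)$ is the Morse differential of $f_g|_{M^g}$.
\item Let $g_1g_2g_3=1$ in $\Gamma$, and suppose that the images of the $g_i$ form a spherical triple generating $H\subset G$. On Morse cocycles representing homogeneous classes $\alpha_i\in H^*(M^{g_i};\Z)$, the area zero part of the count with three inputs is $\pm\int_{M^H}\alpha_1\cup\alpha_2\cup\alpha_3$. Here all components of $M^H$ have the symplectic orientation.
\end{enumerate}
\end{prop}
\begin{proof}
We prove (2). The proof of (1) is the same, with a cylinder as the domain. At first we use the almost complex structure $J_0$ everywhere.

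The domain is the punctured surface $\Sigma$, which consists of a connected compact core and ends $(-\infty,0]\times\R/p_i\Z$. The $H$-equivariant map $u$ is holomorphic on the core. On an end with monodromy $g_i$, it satisfies
$$\partial_su+J_0\partial_tu=\epsilon\nabla f_{i,s}(u),$$
where $f_{i,s}$ is $g_i$-invariant, equals $f_{g_i}$ for $s\ll0$, and vanishes near $s=0$.

\smallskip\noindent{\bf Step 1: the solutions.}
On such an end,
$$\omega(\partial_su,\partial_tu)=|\partial_tu|^2+\epsilon\,\eta_s(\partial_tu),\qquad \eta_s=\omega(\nabla f_{i,s},\cdot).$$
There is a constant $C$ such that every loop $\gamma:\R/p_i\Z\to M$ satisfies
$$\Big|\int\gamma^*\eta_s\Big|\leq C\operatorname{length}(\gamma)^2\leq5C\int|\dot\gamma|^2dt.$$
This is clear for long loops, and follows from Stokes' theorem in a chart for short ones. For $10C\epsilon\leq1$ we get
$$|H|\,a(u)\geq\frac12\int_{\rm core}|du|^2+\frac12\int_{\rm ends}|\partial_tu|^2.$$
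So a solution of area zero is constant on the core, with value $x\in M^H$. On each end it is a gradient half-line in $M^{g_i}$. Conversely, every such configuration is a solution of area zero.

Let $W_i\subset M^{g_i}$ be the set of endpoints of gradient half-lines which converge to $x_i$. It has real codimension $\mu(x_i)$, and is isotopic to the stable manifold of $x_i$ for $-\nabla f_{g_i}$. The moduli space is $M^H\cap W_1\cap W_2\cap W_3$. For generic $f_{i,s}$, the diagonal map $M^H\to\prod M^{g_i}$ is transverse to $\prod W_i$.

\smallskip\noindent{\bf Step 2: regularity.}
Trivialize $TM$ along the half-lines by an invariant Hermitian connection. The linearized operator acts on equivariant maps $\xi$ to $T_xM$. It is $\bar\partial$ on the core and $\partial_s+J_0\partial_t+B(s)$ on the ends, with $\|B(s)\|=O(\epsilon)$.

Let $\xi$ be in the kernel. It decays exponentially, so $\int\xi^*\omega_x=0$. On an end,
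$$\omega_x(\partial_s\xi,\partial_t\xi)=|\partial_t\xi|^2-\omega_x(B(s)\xi,\partial_t\xi).$$
When we integrate the last term over $t$, we may subtract from $\xi$ its average. Wirtinger's inequality then bounds this integral by $O(\epsilon)\int|\partial_t\xi|^2dt$. As in Step 1, $\xi$ is constant on the core and independent of $t$ on the ends. The kernel is therefore $T_xM^H\cap\bigcap_iT_xW_i$, of real dimension $2\dim_xM^H-\sum\mu(x_i)$. By \eqref{eq:RR} for $E=T_xM$, this number equals the index \eqref{eq:index}. Hence the operator is onto.

\smallskip\noindent{\bf Step 3: signs.}
The term $B(s)$ commutes with averaging over $t$. Scale it to zero on the functions of average zero. The estimate of Step 2 holds throughout, so the operator stays onto and keeps its kernel. What remains is the complex linear operator $\bar\partial$ on $\Sigma$, with kernel $T_xM^H$, subject to the three real conditions $\xi\in T_xW_i$. The same deformation applies to the operator on a cap which defines the orientation line of $x_i$. It identifies that line with the coorientation line of $W_i$. By our normalization, $u$ is counted with the sign of the intersection, up to a Koszul sign which depends only on the indices. The total is the Morse-theoretic formula for $\pm\int_{M^H}\alpha_1\cup\alpha_2\cup\alpha_3$.

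\smallskip\noindent{\bf Step 4: perturbation.}
Consider rigid solutions of area zero for almost complex structures tending to $J_0$. By Lemma \ref{lem:pos}, a limit has no sphere bubbles and all its pieces have area zero. These pieces are regular, so the index excludes breaking. Thus the count is unchanged by a small perturbation of $J_0$.
\end{proof}

\section{The algebra of twisted sectors}
\begin{lemma}\label{lem:div}
Let $\Bbbk$ be a field. Every non-zero homogeneous element of $\CA_g(\Bbbk)$ is invertible. Consequently, if $\CA_g(\Bbbk)\neq0$, it has dimension one in each degree of some coset of $2\Z$ in $\Q$, and it vanishes in all other degrees.
\end{lemma}
\begin{proof}
Let $y$ be such an element. By Theorem \ref{thm:std}(4), there is a homogeneous $y'\in\CA_{g^{-1}}$ with $yy'\neq0$. Every non-zero homogeneous element of $\CA_1=\Bbbk[h^{\pm1}]$ is invertible, so $y$ has a homogeneous right inverse. The same holds for that right inverse, and so $y$ is invertible. It follows that $\CA_g=\CA_1y$.
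\end{proof}

For a component $F$ of $M^g$, write $m_F=\dim F$ and $\age(g,F)=\age(g,T_xM)$ for $x\in F$. A \emph{block} is a pair $(F,\tau)$ with $e^{2\pi i\tau}=\lambda_F(g)$. Its generators in $CF(g)$ have degrees in the interval
$$I(F,\tau)=2\age(g,F)+2(n+1)\tau+[0,2m_F].$$
Since $\age(g,F)+\age(g^{-1},F)=n-m_F$, the block $(F,-\tau)$ of $g^{-1}$ has the interval $2n-I(F,\tau)$.

\begin{prop}\label{prop:sector}
Let $g\in\Gamma$.
\begin{enumerate}
\item $\CA_g(\Z)=\bigoplus_{(F,\tau)}T^\tau H^*(F;\Z)$. It is $\Z$ in each degree $\delta$ of a coset of $2\Z$, and zero otherwise. Each such $\delta$ belongs to exactly one block, whose exponent we denote by $\tau_g(\delta)$.
\item A product of homogeneous generators is a generator. Its exponent is at least the sum of the exponents of the factors.
\item The function $\tau_g$ is non-decreasing, and distinct blocks have distinct exponents.
\item $H^*(F;\Z)=\Z[h]/(h^{m_F+1})$ for every component $F$.
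\end{enumerate}
\end{prop}
\begin{proof}
The element $g$ acts on $M$ trivially or with prime order $p$. In the second case, Smith's inequality \cite{Br} gives $\dim H^*(M^g;\F_p)\leq n+1$. Together with \eqref{eq:lef}, this shows that $H^*(M^g;\Q)$ is non-zero and lies in even degrees.

Filter $CF(g)$ by the exponent, using Lemma \ref{lem:pos}. The filtration is finite in each degree. By Proposition \ref{prop:zero}(1), the first page of the spectral sequence over $\Q$ is $\bigoplus T^\tau H^*(F;\Q)$. It degenerates, because the differentials change the parity of $\mu$.

Since $F$ is symplectic, $H^{2j}(F;\Q)\neq0$ for $0\leq j\leq m_F$. By Lemma \ref{lem:div}, the intervals $I(F,\tau)$ must therefore be disjoint, have their endpoints in one coset of $2\Z$, and cover that coset. Distinct intervals are at distance at least $2$, so the differential cannot connect distinct blocks. Over any ring, $CF(g)$ is thus the direct sum of the Morse complexes of its blocks.

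Now apply Lemma \ref{lem:div} over $\F_\ell$ for every prime $\ell$. It shows that $H^*(F;\Z)$ is $\Z$ in each even degree up to $2m_F$ and is zero otherwise. This proves (1). A product of generators is non-zero modulo every $\ell$, so it is a generator. Together with Lemma \ref{lem:pos}, this proves (2).

Let $y\in\CA_g$ and $y'\in\CA_{g^{-1}}$ be generators of degrees $\delta$ and $2n-\delta-2$. By (2), $\int hyy'=\pm1$. The class $y'$ has exponent $-\tau_g(\delta+2)$, and it lives on the component which carries the degree $\delta+2$ of $\CA_g$. So the solutions counted here have area $\tau_g(\delta+2)-\tau_g(\delta)$, and this number is non-negative. If it is zero, Proposition \ref{prop:zero}(2) for the triple $(1,g,g^{-1})$ gives $\int_{M^g}h\cup y\cup y'=\pm1$. Then $\delta$ and $\delta+2$ belong to the same block, and $h\cup y$ is a generator. This proves (3) and (4).
\end{proof}

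In particular, $\chi(F)=m_F+1$. By Lemma \ref{lem:V}, the function $\tau_g$ takes a value $\tau$ exactly as many times as $e^{2\pi i\tau}$ occurs as an eigenvalue of $g$ on $V$.

\begin{definition}
For $r\in\Q$, let $\delta_g(r)$ be the least degree $\delta$ with $\tau_g(\delta)\geq r$.
\end{definition}

\begin{lemma}\label{lem:degree}
We have $\delta_g(r)=2\age_r(g,V)$. If $r>0$, we also have $\delta_g(r)=n+1+N_g(r)$, where $N_g(r)$ is the number of degrees $\delta$ with $|\tau_g(\delta)|<r$.
\end{lemma}
\begin{proof}
Choose $w\in\Gamma$ with $wgw^{-1}=g^{-1}$. It carries the blocks of $g$ to those of $g^{-1}$, preserving ages and exponents. Hence
\begin{equation}\label{eq:sym}
\tau_g(2n-\delta)=-\tau_g(\delta).
\end{equation}
Put $\varphi(\delta)=2\sum_{j=0}^n\tau_g(\delta+2j)-\delta$. Since $\tau_g(\delta+2n+2)=\tau_g(\delta)+1$, the function $\varphi$ is constant. By \eqref{eq:sym} it is odd, so it vanishes. For $\delta=\delta_g(r)$, the $n+1$ terms of the sum are the exponents in $[r,r+1)$. This proves the first formula.

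By \eqref{eq:sym}, the degrees with $|\tau_g(\delta)|<r$ are those strictly between $2n-\delta_g(r)$ and $\delta_g(r)$. There are $\delta_g(r)-n-1$ of them.
\end{proof}

\section{Fixed sets in projective space}\label{sec:fix}
\subsection{Existence and connectedness}
\begin{prop}\label{prop:fixed}
Let $K\subset\Gamma$, let $\lambda:K\to U(1)$ be a character, and put $d=\langle V,\lambda\rangle_K-1$. If $d<0$, then $M(K,\lambda)$ is empty. If $d\geq0$, then it is non-empty and connected, it has dimension $d$, and $\int_{M(K,\lambda)}\omega^d=1$.
\end{prop}
\begin{proof}
If $z\in K$ and $\lambda(z)\neq\sigma$, then $d=-1$ and the set is empty. Otherwise $E=V\otimes\lambda^{-1}$ is a virtual representation of the image $H$ of $K$ in $G$. Lift a spherical triple generating $H$ to elements $g_1,g_2,g_3\in K$ with product $1$. Choose $r_i\in\Q$ with $e^{2\pi ir_i}=\lambda(g_i)$ and $r_1+r_2+r_3=0$. We have $\age_{r_i}(g_i,V)=\age(g_i,E)+(n+1)r_i$. So Lemma \ref{lem:degree} and \eqref{eq:RR} give
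\begin{equation}\label{eq:sum}
\textstyle\sum_i\delta_{g_i}(r_i)=2(n+1-\dim E^H)=2n-2d.
\end{equation}

Suppose that $x\in M(K,\lambda)$, and let $F_i$ be the component of $M^{g_i}$ through $x$. Then $(F_i,r_i)$ is a block, and $\delta_{g_i}(r_i)=2\age(g_i,F_i)+2(n+1)r_i$ by Proposition \ref{prop:sector}(3). Thus $\sum\age(g_i,T_xM)=n-d$. By \eqref{eq:RR} for $T_xM$, the fixed set has dimension $d$ at $x$. In particular $d\geq0$.

Conversely, suppose that $d\geq0$, and let $y_i$ generate $\CA_{g_i}$ in degree $\delta_{g_i}(r_i)$. By \eqref{eq:sum}, the product $y_1\cdot y_2\cdot(y_3h^d)$ is a generator of $\CA_1$ in degree $2n$. So it equals $\pm h^n$, which has exponent $0$. The three factors have exponents at least $r_1,r_2,r_3$. By Proposition \ref{prop:sector}(2), all three inequalities are equalities.

It follows that each $M^{g_i}$ has a component $F_i$ on which $g_i$ has weight $\lambda(g_i)$. Up to sign, the three factors are the classes $1\in H^0(F_1)$, $1\in H^0(F_2)$ and $h^d\in H^{2d}(F_3)$, and only solutions of area zero are counted. Distinct components have distinct weights, so $M^H\cap F_1\cap F_2\cap F_3=M(K,\lambda)$. Proposition \ref{prop:zero}(2) now gives $\int_{M(K,\lambda)}h^d=\pm1$. Every component contributes a positive integer to this integral, so there is exactly one, and it has degree one.
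\end{proof}

\subsection{Positivity of the character}
Proposition \ref{prop:fixed} leaves open the possibility that $V$ has negative multiplicities. We now exclude it. There are two embeddings of $\Gamma$ in $SU(2)$ up to conjugacy, giving two-dimensional representations $R$ and $R'$.

\begin{prop}\label{prop:ineq}
Let $K$ be $\Gamma$ or a binary tetrahedral subgroup of $\Gamma$. Then $\langle V,\Sym^kR\rangle_K\geq0$ for all $k\geq0$, and the same holds for $R'$.
\end{prop}
\begin{proof}
The argument is the same for $R$ and $R'$. We may assume that $(-1)^k=\sigma$, since otherwise the inner product is zero. Let $(p_1,p_2,p_3)$ be $(2,3,5)$ or $(2,3,3)$, according to $K$. The binary polyhedral group $K$ has generators with
$$g_1^{p_1}=g_2^{p_2}=g_3^{p_3}=g_1g_2g_3=z,$$
where $g_i$ has eigenvalues $e^{\pm\pi i/p_i}$ on $R$. Their images form a spherical triple generating the image $H$ of $K$.

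Put $r_i=(k+2)/2p_i$, and let $y_i$ generate $\CA_{g_i}$ in degree $\delta_{g_i}(r_i)$. The product $y_1y_2y_3$ is a generator of $\CA_z$. Its exponent $\tau$ lies in $\frac k2+\Z$, and
$$\tau\geq\frac{k+2}2\Big(\frac1{p_1}+\frac1{p_2}+\frac1{p_3}\Big)>\frac{k+2}2.$$
Hence $\tau\geq(k+4)/2$, and the degree of the product is at least $(n+1)(k+4)$. By Lemma \ref{lem:degree}, this reads
\begin{equation}\label{eq:N}
\textstyle\sum_iN_{g_i}(r_i)\geq(k+1)(n+1).
\end{equation}

Since $g_i^{p_i}=z$, all exponents for $g_i$ lie in $\frac k{2p_i}+\frac1{p_i}\Z$. The points of this set in $(-r_i,r_i)$ are the numbers $j/2p_i$ with $j=-k,-k+2,\dots,k$. They correspond exactly to the eigenvalues of $g_i$ on $\Sym^kR$. Therefore $N_{g_i}(r_i)=\dim E^{g_i}$, where $E=V\otimes(\Sym^kR)^*$ is a virtual representation of $H$. So \eqref{eq:N} says that $\sum\dim E^{g_i}\geq\dim E$. By \eqref{eq:scott}, $\dim E^H\geq0$.
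\end{proof}

\begin{theorem}\label{thm:cpn}
Let $A_5$ act symplectically on a quantum projective space $M$ of dimension $n$. Then $V$ is the character of a representation of $\Gamma$ of dimension $n+1$. For every $K\subset\Gamma$ and $\lambda:K\to U(1)$, the set $M(K,\lambda)$ is empty if $\langle V,\lambda\rangle_K=0$. Otherwise it is connected, of dimension $\langle V,\lambda\rangle_K-1$ and of degree one.
\end{theorem}
\begin{proof}
In view of Proposition \ref{prop:fixed}, only the first claim remains. The nine irreducible representations of $\Gamma$ are $\Sym^kR$ for $0\leq k\leq5$, the representations $R'$ and $\Sym^2R'$, and the four-dimensional representation $\rho$ of $A_5$. Proposition \ref{prop:ineq} covers all of them except $\rho$.

Let $K$ be a binary tetrahedral subgroup. Then $\Ind_K^\Gamma1=1+\rho$, so
$$\langle V,\rho\rangle_\Gamma=\langle V,1\rangle_K-\langle V,1\rangle_\Gamma.$$
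If $\langle V,1\rangle_\Gamma=0$, this is non-negative by Proposition \ref{prop:ineq} for $K$. If $\langle V,1\rangle_\Gamma>0$, then $\emptyset\neq M(\Gamma,1)\subset M(K,1)$. By Proposition \ref{prop:fixed}, $\langle V,\rho\rangle_\Gamma$ is the codimension of this inclusion.
\end{proof}

\section{Balls and fillings}
We use the Eliashberg--Floer--McDuff theorem in the following form: a connected exact filling of the standard contact sphere $S^{2n-1}$, $n\geq2$, is diffeomorphic to a ball. See \cite[Theorem 1.5]{Mc2}, and \cite{Gr}, \cite{Mc1} for $n=2$.

\subsection{Round fillings}
\begin{definition}
A \emph{round filling} is a compact connected exact symplectic manifold $(W,d\theta)$ of dimension $n\geq2$ with convex boundary, such that the Reeb flow of $\theta|_{\partial W}$ is a free action of $\R/\Z$, with reduced space symplectomorphic to the standard $\CP^{n-1}$ with lines of area one.
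\end{definition}

After rescaling the symplectic form, the closed unit ball is an example.

Let a finite group act symplectically on $W$. It preserves the oriented characteristic foliation of $\partial W$. So every pull-back of $\theta$ is positive on the leaves and has integral $1$ over each of them. After averaging, we may therefore assume that $\theta$ is invariant. Collapsing the Reeb circles, that is, taking the symplectic cut, gives a closed symplectic manifold with a group action
$$M=\mathring W\cup Y.$$
Here $Y\cong\CP^{n-1}$ is an invariant hypersurface with normal bundle $\mathcal O(1)$.

\begin{lemma}\label{lem:cap}
$M$ is a quantum projective space.
\end{lemma}
\begin{proof}
The boundary of $W$ is the standard contact sphere, so $W$ is a ball. Hence $M$ is simply connected, and restriction to $Y$ is an isomorphism on cohomology below the top degree. Thus $h=[\omega]$ is Poincar\'e dual to $Y$, and $\int_Mh^n=\int_Yh^{n-1}=1$. Adjunction gives $c_1(M)=(n+1)h$.

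Choose a compatible almost complex structure, not necessarily invariant, which agrees near $Y$ with the one near a hyperplane in $\CP^n$. A holomorphic sphere of area one has intersection number one with $Y$. If it passes through two points of $Y$, then it lies in $Y$ by positivity of intersections. So it is the line through these points, which is regular. The count of lines through two points is therefore $1$, which means that $h^{*(n+1)}=T$.
\end{proof}

\begin{theorem}\label{thm:ball}
For every symplectic action of $A_5$ on a round filling $W$, the fixed set is non-empty and connected.
\end{theorem}
\begin{proof}
Both $M$ and $Y$ are quantum projective spaces. Let $V_M$ and $V_Y$ be their characters. Since $\Gamma$ is perfect, its lift to $\CL$ is unique over any connected invariant submanifold. So the lift over $M$ restricts to the lift over $Y$.

Over $\mathring W$, the bundle $\CL$ is the trivial bundle with the connection defined by the invariant form $\theta$. The product action is a lift, so it is the given one. Hence all fixed points in $\mathring W$ have weight $1$. By \eqref{eq:lef}, the compactly supported Euler characteristic of $\mathring W^g=M^g\setminus Y^g$ is $(n+1)-n=1$. It follows that
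$$V_M=V_Y+1.$$

By Theorem \ref{thm:cpn} for $Y$, the number $d=\langle V_Y,1\rangle_\Gamma$ is non-negative. The set $Y^G=Y(\Gamma,1)$ has dimension $d-1$, and is empty if $d=0$. By the same theorem for $M$, the set $M^G=M(\Gamma,1)$ is non-empty, connected and of dimension $d$. So $\mathring W^G=M^G\setminus Y^G$ is non-empty and connected. It is dense in $W^G$, because the Liouville vector field is invariant and transverse to the boundary.
\end{proof}

\subsection{Fillings of linear spheres}
Let $U$ be a unitary representation of a finite group $H$, with $\dim U\geq2$. An \emph{equivariant exact filling} of $S(U)$ is a compact connected exact symplectic manifold $(W,d\theta)$ with convex boundary, together with an action of $H$ preserving $\theta$, such that $\partial W$ is equivariantly contactomorphic to $S(U)$. After attaching a piece of the symplectization and rescaling, $W$ is a round filling with the standard contact form on its boundary.

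\begin{theorem}\label{thm:fill}
The fixed set $W^H$ is contractible in each of the following cases:
\begin{enumerate}
\item $U^H\neq0$;
\item every composition factor of $H$ is cyclic or $A_5$.
\end{enumerate}
\end{theorem}
\begin{proof}
The set $W^H$ is a compact exact symplectic manifold with convex boundary $S(U^H)$. Its components without boundary are points.

Suppose first that $H$ is solvable. We use induction on $|H|$. Let $N\subset H$ be normal of prime index $p$. Then $W^N$ is contractible, so $W^H$ is $\F_p$-acyclic by Smith theory \cite{Br}. According to $\dim U^H$, it is a point, an acyclic surface, or a connected filling of a standard sphere of real dimension at least $3$. In each case it is contractible.

Next suppose that $d=\dim U^H\geq1$. For every cyclic $C\subset H$, the set $W^C$ is connected and meets the boundary. So for $x\in W^H$, the representations $T_xW$ and $U$ agree on all cyclic subgroups, and hence are isomorphic. Every component of $W^H$ therefore has dimension $d$ and meets the connected set $S(U^H)$. Thus $W^H$ is connected, and it is a ball if $d\geq2$.

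If $d=1$, let $Z\subset M$ be the closed surface obtained from $W^H$. It has area one. For cyclic $C$, the contractible filling $W^C$ closes up to a manifold with first Chern class $(\dim U^C+1)h$. This is Lemma \ref{lem:cap} if $\dim U^C\geq2$, and is clear otherwise. By Artin's induction theorem, $1=\sum_Ca_C\Ind_C^H1$ with $a_C\in\Q$, and then $\sum a_C=1$. Applying this identity to the $H$-bundle $TM|_Z$ gives
$$c_1(TZ)[Z]=\textstyle\sum_Ca_C(\dim U^C+1)=d+1=2.$$
So $Z$ is a sphere and $W^H$ is a disc. This proves case (1).

For case (2) we again use induction on $|H|$, and we may assume that $U^H=0$. Then $W^H$ is finite. Let $N\subset H$ be normal with $H/N$ simple, so that $W^N$ is contractible. If $H/N$ is cyclic, $W^H$ is a single point by Smith theory. If $H/N=A_5$, then either $U^N=0$ and $W^N$ is a point, or $\dim U^N\geq3$ and $W^N$ is a round filling. In the latter case, $W^H$ is a single point by Theorem \ref{thm:ball}.
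\end{proof}

The condition in (2) passes to subgroups. So all fixed sets of $W$ are contractible under this condition, and Theorem \ref{thm:C} follows from the equivariant Whitehead theorem.

\section{An example and some questions}\label{sec:ex}
\subsection{The linear action on $\CP^2$}
Let $M=P(\Sym^2R)$, and take $g_i$ as in the proof of Proposition \ref{prop:ineq} with $K=\Gamma$ and $k=0$. The element $g_i$ has eigenvalues $1$ and $e^{\pm2\pi i/p_i}$ on $V=\Sym^2R$. Each class $y_i$ has degree $4$ and exponent $1/p_i$. Their product has degree $12$, so it is $\pm T^2$, and \eqref{eq:N} is an equality. Here $d=-1$, and indeed $A_5$ has no fixed point on $M$. Thus the rounding from $31/30$ to $2$ gives the best possible inequality.

\subsection{Other simple groups}
We used spherical triples twice. The vanishing of $H^1(\Sigma,\mathcal O)$ makes the constant solutions regular in Proposition \ref{prop:zero}, and the inequality $\sum1/p_i>1$ gains a unit of exponent in Proposition \ref{prop:ineq}. The group $A_5$ is the only non-abelian finite simple group which acts non-trivially on the Riemann sphere, so neither step extends to the others.

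We do not know whether every symplectic action of $PSL_2(\F_7)$ on the closed unit ball has a fixed point. For $A_5$ itself, we do not know whether the fixed set in Theorem \ref{thm:B} always has the cohomology of a projective space.

\end{document}
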